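\documentclass[10pt,oneside]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}
\title{\textbf{Weak solutions to the drift-flux system with general pressure laws below the Lions exponent}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
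Global weak solutions with finite energy are constructed for the drift-flux model on the torus. In three dimensions both adiabatic exponents may be as small as $5/3$, in place of $9/5$. The pressure need not be monotone, its derivatives may grow arbitrarily fast, and the initial densities need not be comparable. If the pressure of one pure phase increases uniformly at large densities, its exponent need only exceed $9/8$. The main step is to prove that Serre's estimate for inviscid gases, a gain of $1/d$ in the integrability of the density, holds for viscous flows.
\end{abstract}
\noindent\textbf{Key words:} Two-phase flow, drift-flux model, global weak solutions, non-monotone pressure, compensated integrability, optimal transport

\section{Introduction}

The drift-flux model describes two compressible fluids which move with a common velocity. We study its initial value problem (IVP) on $\T=\R^d/\mathbb{Z}^d$, $d\geq2$:
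\begin{equation}\label{two}
\left\{
\begin{aligned}
&\partial_t\rho+\dive(\rho u)=0,\\
&\partial_t n+\dive(nu)=0,\\
&\partial_t\big((\rho+n)u\big)+\dive\big((\rho+n)u\otimes u\big)+\nabla P(\rho,n)=\mathcal{L}u:=\mu\Delta u+(\mu+\lambda)\nabla\dive u,
\end{aligned}
\right.
\end{equation}
\begin{equation}\label{d}
(\rho,n,(\rho+n)u)|_{t=0}=(\rho_0,n_0,m_0).
\end{equation}
Here $\rho,n\geq0$ are the densities, $u$ is the velocity, $\mu>0$ and $\nu:=2\mu+\lambda>0$. With $\R_+=[0,\infty)$, we assume that
\begin{equation}\label{P}
\left\{
\begin{aligned}
&P\in C(\R_+^2),\qquad P(0,0)=0,\\
&C_0^{-1}(\rho^\gamma+n^\alpha)-C_0\leq P(\rho,n)\leq C_0(\rho^\gamma+n^\alpha+1),\\
&s\mapsto P(s\rho,sn)\ \text{is locally Lipschitz on }(0,\infty)\text{ for each }(\rho,n).
\end{aligned}
\right.
\end{equation}
The condition $P(0,0)=0$ is only a normalization.

For the pressure $P=\rho^\gamma+n^\alpha$ in three dimensions, Vasseur-Wen-Yu \cite{VWY} obtained global weak solutions when $\gamma>\frac95$ and either the initial densities are comparable or $\alpha$ is close to $\gamma$. Wen \cite{Wen} covered all $\gamma,\alpha\geq\frac95$, and his theorem is still the existence result used in recent work such as \cite{BZ}. Novotn\'y-Pokorn\'y \cite{NP} treated pressures which are non-monotone on a compact set, under a domination condition on the densities. The closest work to ours is that of Li-Shou \cite{LS}. They allow $C^1$ pressures without monotonicity and densities without domination, provided that
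\begin{equation}\label{old}
\gamma,\alpha\geq\frac{3d}{d+2}\ \ (d=2,3),\qquad \gamma,\alpha>\frac d2\ \ (d\geq4),\qquad |\nabla P|\leq C(1+\rho^{\widetilde\gamma-1}+n^{\widetilde\alpha-1}),
\end{equation}
where $\widetilde\gamma,\widetilde\alpha$ do not exceed the integrability exponents of the densities.

When one density vanishes, (\ref{two}) is the barotropic Navier-Stokes system. For the $\gamma$-law with $d=3$, existence is due to Lions \cite{Lions} for $\gamma\geq\frac95$ and to Feireisl-Novotn\'y-Petzeltov\'a \cite{FNP} for $\gamma>\frac32$. Recent preprints reach $\gamma>\frac43$ on $\mathbb{T}^3$ (Hong-Peng-Zhu \cite{HPZ}) and $\gamma>\frac98$ on $\R^3$ (Liu-Zhang \cite{LZ}). These results, and the extension \cite{F} of \cite{FNP}, concern one density and a pressure which is monotone at large densities. For general non-monotone pressures, the theory of Bresch-Jabin \cite{BJ} requires $\gamma>\frac95$ and a growth bound on $P'$.

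To our knowledge, the case in which both exponents are below $\frac95$ has remained open in three dimensions, even for $P=\rho^\gamma+n^\alpha$. The purpose of this paper is to lower this threshold to $\frac53$, to let one exponent go much lower, and to remove the condition on $\nabla P$. We use the notion of solution of \cite{LS}.

\begin{defn}\label{def}
A global weak solution to the IVP (\ref{two})-(\ref{d}) is a triple $(\rho,n,u)$ with $\rho,n\geq0$ which has the following properties for every $T>0$.

{\rm(1)} $\rho$, $n$ and $(\rho+n)u$ are weakly continuous on $[0,T]$ with values in $L^\gamma$, $L^\alpha$ and $L^{\frac{2\min\{\gamma,\alpha\}}{\min\{\gamma,\alpha\}+1}}$, respectively, and satisfy (\ref{d}). Moreover, $u\in L^2(0,T;H^1)$ and $\sqrt{\rho+n}\,u\in L^\infty(0,T;L^2)$.

{\rm(2)} The equations (\ref{two}) hold in distributions.

{\rm(3)} If $f\in\{\rho,n\}$ and $b\in C^1(\R)$ is constant for large arguments, then
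$\partial_tb(f)+\dive(b(f)u)=(b(f)-fb'(f))\dive u$ in distributions.

{\rm(4)} For a.e. $t\in(0,T)$,
\[
\int_{\T}\Big[\frac{\rho+n}{2}|u|^2+G(\rho,n)\Big](t)+\int_0^t\!\!\int_{\T}\big[\mu|\nabla u|^2+(\mu+\lambda)(\dive u)^2\big]\leq\int_{\T}\Big[\frac{|m_0|^2}{2(\rho_0+n_0)}+G(\rho_0,n_0)\Big].
\]
Here, for a state $z=(z_1,z_2)\in\R_+^2$, we write $|z|:=z_1+z_2$ and
\[
G(z):=|z|\int_1^{|z|}P\Big(\frac{sz}{|z|}\Big)\frac{ds}{s^2},\qquad G(0):=0.
\]
\end{defn}

The initial data will always satisfy
\begin{equation}\label{data}
0\leq\rho_0\in L^\gamma,\qquad 0\leq n_0\in L^\alpha,\qquad m_0=0\ \text{on }\{\rho_0+n_0=0\},\qquad \frac{m_0}{\sqrt{\rho_0+n_0}}\in L^2.
\end{equation}
We put
\[
\gamma_2:=1,\qquad \gamma_d:=\frac{d(2d-3)}{4(d-1)}\quad(d\geq3),
\]
so that $\gamma_3=\frac98$, $\gamma_4=\frac53$, and $\gamma_d<\frac d2-\frac14$ for $d\geq3$. Our first result assumes a one-sided domination.

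\begin{theorem}\label{thm1}
Assume (\ref{P}), (\ref{data}) and $n_0\leq\overline c\rho_0$ for some $\overline c\geq1$. If
\[
\gamma\geq2-\frac1d,\qquad\gamma>\gamma_d,\qquad\alpha\geq1,
\]
then the IVP (\ref{two})-(\ref{d}) has a global weak solution.
\end{theorem}

Without domination we have the following.

\begin{theorem}\label{thm2}
Assume (\ref{P}), (\ref{data}) and
\[
\gamma\geq2-\frac1d,\qquad\gamma,\alpha>\gamma_d.
\]
Then the IVP (\ref{two})-(\ref{d}) has a global weak solution in each of the following cases:

{\rm(a)} $\alpha\geq2-\frac1d$;

{\rm(b)} $n_0=0$ a.e. on $\{\rho_0=0\}$;

{\rm(c)} $P(0,\cdot)$ is locally Lipschitz on $\R_+$, and $\partial_nP(0,n)\geq c>0$ for a.e. large $n$.
\end{theorem}

Both theorems rest on an estimate which holds for every weak solution.

\begin{theorem}\label{thm3}
Assume (\ref{P}) and (\ref{data}) with $\gamma,\alpha>1$. Every weak solution satisfies
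\[
\int_0^T\!\!\int_{\T}(\rho^\gamma+n^\alpha)(\rho+n)^{\frac1d}\,dxdt\leq C,
\]
where $C$ depends only on $d,T,\mu,\lambda,\gamma,\alpha,C_0$, the total mass and the initial energy.
\end{theorem}

\begin{remark}
The ranges of exponents compare as follows. In no dimension do we need the bound on $\nabla P$ in (\ref{old}).
\begin{center}\upshape
\begin{tabular}{c|c|c|c}
$d$&\cite{LS}&Theorem \ref{thm2}(a)&Theorem \ref{thm2}(b),(c)\\\hline
$2$&$\gamma,\alpha\geq3/2$&$\gamma,\alpha\geq3/2$&$\gamma\geq3/2,\ \alpha>1$\\
$3$&$\gamma,\alpha\geq9/5$&$\gamma,\alpha\geq5/3$&$\gamma\geq5/3,\ \alpha>9/8$\\
$4$&$\gamma,\alpha>2$&$\gamma,\alpha\geq7/4$&$\gamma\geq7/4,\ \alpha>5/3$\\
$\geq5$&$\gamma,\alpha>d/2$&$\gamma,\alpha>\gamma_d$&$\gamma,\alpha>\gamma_d$
\end{tabular}
\end{center}
For $d=3$ and arbitrary data (\ref{data}), one may take $P=\rho^{5/3}+n^{7/5}$, a mixture of a monatomic and a diatomic gas, or $P=(\rho^{5/3}+n^{5/3})(2+\sin e^{\rho+n})$.
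\end{remark}

\begin{remark}
With $n_0=0$ and $d=3$, Theorem \ref{thm1} solves the Navier-Stokes system for every locally Lipschitz pressure comparable to $\rho^\gamma$ at infinity, $\gamma\geq\frac53$. This extends the result of \cite{BJ} on non-monotone pressures. With $\rho_0=0$, Theorem \ref{thm2}(c) gives on $\mathbb{T}^3$ the range of \cite{LZ}, which we do not improve.
\end{remark}

\begin{remark}
For inviscid gases, the estimate of Theorem \ref{thm3} is due to Serre \cite{Serre}. For a viscous $\gamma$-law fluid it says that $\rho\in L^{\gamma+1/d}$. The classical gain \cite{Lions} is $\frac{2\gamma}d-1$, which is smaller when $\gamma<\frac{d+1}2$. The gain obtained in \cite{HPZ} for $d=3$ is any number below $\frac16$.
\end{remark}

\begin{remark}
We do not reach the full range $\gamma,\alpha>1$. The condition $\gamma\geq2-\frac1d$ is used only to obtain $\rho\in L^2$, which keeps the density bounded along almost every particle path. We do not know whether the composition of the mixture remains compact when both exponents are smaller.
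\end{remark}

Let us describe the proofs. Serre's estimate can be obtained by testing the momentum equation with the optimal transport map from the density to the Lebesgue measure. The viscous term requires the derivative of this map in $L^2$, which is not available. In \cite{HPZ} the derivative is capped at one height by means of barycentric transport, at the price of half of the gain. We use a transport problem with many stages instead. The cap at stage $j$ is $4^j$, and it is raised only on a set where the mean density is at least of order $4^j$, up to a power of $j$. The resulting map satisfies
\[
h\gtrsim\sigma^{1/d},\qquad\int h^2\lesssim1+\int\sigma^{1+\kappa}h\quad\text{for every }\kappa>0,
\]
up to the last cap, where $h$ is its divergence and $\sigma$ is the density. The pressure term then absorbs the viscous term.

The convective term is handled by a bound on the momentum in $L^2(0,T;H^{-s})$ with $s<1$, as in \cite{LZ}. For the strong convergence of the densities we follow their Young measure along the paths of the limit flow. On almost every path no mass arrives from infinite density, and uniqueness for a scalar ordinary differential equation shows that the measure stays a Dirac mass. This is why only local regularity of $P$ is needed.

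Section 2 introduces the approximate solutions, and Section 3 constructs the test functions. Section 4 contains the uniform estimates and the passage to the limit. Auxiliary lemmas are collected in the Appendix.

\section{Approximation by artificial pressure}

We may assume that the total mass is positive. Put $\gamma_0:=\gamma$ in Theorem \ref{thm1} and $\gamma_0:=\min\{\gamma,\alpha\}$ otherwise. We write $\int$ for $\int_{\T}dx$, $\iint$ for $\int_0^T\!\int_{\T}dxdt$, and $L^q_{x,t}$ for $L^q(\T\times(0,T))$. For $0<r<1$, $f_r$ is the convolution of $f$ in $x$ with the Gaussian of variance $r^2$. Constants $C$ may depend on $T$ and the data, but not on the parameters $\delta$, $r$ and $J$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and let $T_k(s):=\int_0^s\chi(\tau/k)d\tau$.

Let $p_0:=\gamma+\alpha+d$. For small $\delta>0$, choose $\widetilde P_\delta\in C^1(\R^2_+)$ with $|\widetilde P_\delta-P|\leq\delta$ and $\widetilde P_\delta(0)=0$. Define
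\begin{align*}
P_\delta(z)&:=\chi(\delta|z|)\widetilde P_\delta(z)+\delta|z|^{p_0},\\
(\rho_{0,\delta},n_{0,\delta},m_{0,\delta})&:=(\rho_0,n_0,m_0)\mathbf{1}_{\{\rho_0+n_0\leq\delta^{-1/(2p_0)}\}}+(\delta,\delta,0),
\end{align*}
and let $G_\delta$ be the free energy associated with $P_\delta$.

\begin{prop}\label{prop21}
Under the assumptions of Theorem \ref{thm1} or Theorem \ref{thm2}, the system (\ref{two}) with this pressure and these data has a global weak solution $(\rho_\delta,n_\delta,u_\delta)$. Its initial energy tends to that of $(\rho_0,n_0,m_0)$, and $n_\delta\leq\overline c\rho_\delta$ in the case of Theorem \ref{thm1}. Write
\[
z_\delta:=(\rho_\delta,n_\delta),\qquad\vartheta_\delta:=\rho_\delta+n_\delta,\qquad m_\delta:=\vartheta_\delta u_\delta,\qquad\Pi_\delta:=P_\delta(z_\delta)+C_0+2.
\]
Then
\begin{equation}\label{unif}
\left\{
\begin{aligned}
&1+\rho_\delta^\gamma+n_\delta^\alpha+\vartheta_\delta^{\gamma_0}+\delta\vartheta_\delta^{p_0}\leq C\Pi_\delta,\qquad\int\vartheta_\delta\geq\frac1C,\\
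&\|\vartheta_\delta|u_\delta|^2+\Pi_\delta\|_{L^\infty(0,T;L^1)}+\|u_\delta\|_{L^2(0,T;H^1)}\leq C.
\end{aligned}
\right.
\end{equation}
\end{prop}

\begin{proof}
We use the following special case of \cite[Theorems 1.1 and 1.2]{LS}. Let $p_0>d$. Suppose that a $C^1$ pressure satisfies $(\ref{P})_2$ with both exponents equal to $p_0$, and has gradient $O(1+|z|^{p_0-1})$. Suppose that the initial densities are bounded above and away from zero, and that the initial momentum is in $L^2$. Then a global weak solution exists. This applies for each fixed $\delta$. The inequality $n_\delta\leq\overline c\rho_\delta$ follows by renormalizing the equation for $n_\delta-\overline c\rho_\delta$ (Lemma \ref{DL}).

The function $G$ is continuous, and $|G(z)|\leq C(1+z_1^\gamma+z_2^\alpha+|z|^{\gamma_0})$. Also $|G_\delta-G|\leq C\delta(1+|z|^{p_0})$ for $|z|\leq1/\delta$. So the initial energies converge, by dominated convergence.

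Since $\delta|z|^{p_0}\geq|z|^{p_0-1}$ for $|z|\geq1/\delta$, the function $P_\delta+C_0+2$ is comparable to $1+z_1^\gamma+z_2^\alpha+\delta|z|^{p_0}$, uniformly in $\delta$. This gives the first inequality of (\ref{unif}). It also gives $G_\delta\geq C^{-1}P_\delta-C(1+|z|)$, as one sees for $|z|\geq2$ by keeping the interval $[|z|/2,|z|]$ in the definition of $G_\delta$. Mass is conserved, and the dissipation is at least $\min\{\mu,\nu\}\|\nabla u_\delta\|_{L^2}^2$. Thus the energy inequality bounds $\vartheta_\delta|u_\delta|^2$, $\Pi_\delta$ and $\nabla u_\delta$. Finally, as $\gamma_0>1$, at each time $\vartheta_\delta\geq1/C$ on a set of measure at least $1/C$. The Poincar\'e inequality then bounds $u_\delta$.
\end{proof}

\section{Construction of test functions}

This section does not involve the equations. We identify a density $\sigma$ with the measure $\sigma dx$.

\begin{prop}\label{prop31}
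Let $\gamma_0>1$ and let $J\geq1$ be an integer. There is a real-valued functional $\mathcal{E}$ on the probability measures on $\T$ with the following property. For each bounded probability density $\sigma$ there is $V\in C^{1,1}(\T)$ such that $|\nabla V|\leq\sqrt d$, $M:=I-D^2V\geq0$ and, with $h:=\tr M$,
\begin{align}
&\mathcal{E}\big((\id+\zeta)_\#\sigma\big)\leq\mathcal{E}(\sigma)+\int\sigma\Big(\nabla V\cdot\zeta+\frac12|\zeta|^2\Big)\quad\text{for all }\zeta\in C(\T;\R^d),\label{E1}\\
&h\geq\frac12\min\{\sigma^{\frac1d},4^J\}\quad\text{a.e.},\label{E2}\\
&\int h^2\leq C+C\int\sigma^{\gamma_0}h.\label{E3}
\end{align}
The constant $C$ depends only on $d$ and $\gamma_0$.
\end{prop}

Each stage of the construction combines a barycentric transport \cite{ABC,GJ,HPZ} with an upper bound on the density, as in models of congested motion \cite{MRS}. Functions on $\T$ are viewed as periodic functions on $\R^d$. Let $\mathcal{C}_s$ be the class of periodic $f$ such that $f+\frac{|\cdot|^2}{2s}$ is convex. Let $\Gamma_sf$ be the largest element of $\mathcal{C}_s$ below $f$, and let
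\[
Q_tf(x):=\min_{y\in\R^d}\Big\{f(y)+\frac{|x-y|^2}{2t}\Big\},\qquad Q_0f:=f.
\]
We use the properties of these operators in Lemma \ref{inf} freely. For $1\leq j\leq J$, put
\[
t_j:=1+\frac1j,\qquad s_j:=t_j+4^{-j},\qquad K_j:=\Big(\frac4{t_j}\Big)^d,\qquad\tau_j:=t_j-t_{j+1},\qquad\text{where }t_{J+1}:=0.
\]

A \emph{plan} for $\sigma$ is the joint law of random variables $X,Y_j\in\T$ and $\xi_j\in\R^d$ $(1\leq j\leq J)$ such that $X$ has law $\sigma$, $|\xi_j|\leq\sqrt d$ and $\E[\xi_j\,|\,Y_j]=0$. Set $Z_{J+1}:=X$ and $Z_j:=Y_j+\xi_j$. Thus a particle visits $X,Y_J,Z_J,\dots,Y_1,Z_1$ in this order. The cost of a plan is
\[
\mathcal{A}:=\E\sum_{j=1}^J\Big(\frac{\dist(Z_{j+1},Y_j)^2}{2\tau_j}+\frac{|\xi_j|^2}{2s_j}\Big).
\]
We define $\mathcal{E}(\sigma)$ as the least cost among plans for which each $Z_j$ has a density at most $K_j$. Such plans exist because $K_j>1$, and they form a weakly compact set, so the minimum is attained.

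Given nonnegative $q_1,\dots,q_J\in C(\T)$, define
\[
V_0:=0,\qquad W_j:=\Gamma_{s_j}(V_{j-1}+q_j),\qquad V_j:=Q_{\tau_j}W_j,\qquad L_j:=\id-\tau_j\nabla V_j.
\]
Let $\Sigma_j:=\{q_j>0\}$. Let $\mathcal{N}_j$ be the Borel set of midpoints of nontrivial segments on which $W_j+\frac{|\cdot|^2}{2s_j}$ is affine.

\begin{lemma}\label{lemma31}
The functions $q_j$ can be chosen so that $W_j=V_{j-1}+q_j$ and an optimal plan satisfies:

{\rm(1)} $Y_j=L_j(Z_{j+1})$ and $\dist(Z_{j+1},Y_j)=\tau_j|\nabla V_j(Z_{j+1})|$ almost surely;

{\rm(2)} $Z_j=Y_j$ almost surely on $\{Y_j\notin\mathcal{N}_j\}$;

{\rm(3)} the density of $Z_j$ equals $K_j$ a.e. on $\Sigma_j$.
\end{lemma}

\begin{proof}
For every plan and every $q$, the definition of $V_j$ and the Jensen inequality give
\begin{equation}\label{DP}
V_j(Z_{j+1})\leq W_j(Y_j)+\frac{\dist(Z_{j+1},Y_j)^2}{2\tau_j},\qquad\E W_j(Y_j)\leq\E\Big[W_j(Z_j)+\frac{|\xi_j|^2}{2s_j}\Big].
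\end{equation}
Since $W_j\leq V_{j-1}+q_j$, summation yields $\int\sigma V_J\leq\mathcal{A}+\sum_j\E q_j(Z_j)$. Equality holds for the plan in which $Y_j=L_j(Z_{j+1})$ and $\xi_j$ is chosen by Lemma \ref{inf}(3). The plans form a convex, weakly compact set, and $\mathcal{A}+\sum_j(\E q_j(Z_j)-K_j\int q_j)$ is continuous and affine in the plan and in $q$. By the minimax theorem,
\begin{equation}\label{dual}
\mathcal{E}(\sigma)=\sup_{q\geq0}\Big\{\int\sigma V_J-\sum_jK_j\int q_j\Big\}.
\end{equation}

We have $V_{j-1}\in\mathcal{C}_{s_j}$, because $s_{j-1}-\tau_{j-1}>s_j$ for $j\geq2$. Hence $W_j\geq V_{j-1}$, and replacing $q_j$ by $W_j-V_{j-1}\in[0,q_j]$ changes neither $W_j$ nor $V_j$. After this replacement the $q_j$ are $2\sqrt d$-Lipschitz. As $V_J\leq\sum_j\max q_j$ and $K_j>1$, a maximizing sequence of this form is bounded. So the supremum in (\ref{dual}) is attained, with $W_j=V_{j-1}+q_j$.

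For this $q$ and an optimal plan, (\ref{dual}) forces $\E q_j(Z_j)=K_j\int q_j$ and equality in (\ref{DP}). This proves (3) and (1). By equality in the Jensen inequality, the law of $y+\xi_j$ given $Y_j=y$ is carried by the compact convex set where $W_j+\frac{|\cdot|^2}{2s_j}$ meets a supporting plane at $y$. If $y\notin\mathcal{N}_j$, then $y$ is an extreme point of this set, and so $\xi_j=0$.
\end{proof}

Fix these $q_j$ and an optimal plan. Put $v_j:=Q_{t_j}W_j=Q_{t_{j+1}}V_j$ and $V:=v_J=V_J$. Then
\begin{equation}\label{vj}
v_1\leq\dots\leq v_J,\qquad-4^jI\leq D^2v_j\leq t_j^{-1}I.
\end{equation}
The minimizers in $Q_{t_j}W_j$ and in $Q_{t_{j+1}}V_j$ are given, respectively, by the maps
\[
S_j:=\id-t_j\nabla v_j,\qquad R_j:=\id-t_{j+1}\nabla v_j,
\]
and $S_j=L_j\circ R_j$. Since $DR_j\geq(1-t_{j+1}/t_j)I\geq(j+1)^{-2}I$, the map $R_j$ is bi-Lipschitz. Define $\Omega_J:=\emptyset$ and, for $j<J$,
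\[
\Omega_j:=\{v_{j+1}>v_j\}=R_j^{-1}(\Sigma_{j+1}).
\]
The two sets agree because $v_{j+1}=Q_{t_{j+1}}(V_j+q_{j+1})$ and the minimizer in $Q_{t_{j+1}}V_j$ is unique. The next lemma says that a cap is raised only where it has been reached.

\begin{lemma}\label{lemma32}
Let $j<J$. At a.e. point of $\Omega_j$, the matrix $D^2v_j$ has the eigenvalue $-4^j$. Up to null sets, $\Omega_{j+1}\subset\Omega_j$ and $\Omega_j=\{V>v_j\}$. Moreover,
\begin{equation}\label{vol}
|\Omega_j|\leq4^{-j}(j+1)^{2d-2}|\Sigma_{j+1}|.
\end{equation}
\end{lemma}

\begin{proof}
The Lipschitz constant $\ell$ of $L_j$ satisfies $\ell\leq s_j/(s_j-\tau_j)<t_j/t_{j+1}$. Hence $K_j\ell^d<K_{j+1}$. Let $B:=\Sigma_{j+1}\setminus L_j^{-1}(\mathcal{N}_j)$. By Lemma \ref{lemma31},
\[
K_{j+1}|B|=\mathbb{P}(Z_{j+1}\in B)\leq\mathbb{P}(Z_j\in L_j(B))\leq K_j\ell^d|B|,
\]
so $|B|=0$. Thus $S_j(x)\in\mathcal{N}_j$ for a.e. $x\in\Omega_j$, and Lemma \ref{inf}(2) gives the eigenvalue.

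Almost everywhere outside $\Omega_j$ we have $D^2v_{j+1}=D^2v_j\geq-4^jI$. The first assertion, applied to $j+1$ when $j+1<J$, shows that $|\Omega_{j+1}\setminus\Omega_j|=0$. Consequently $\{V>v_j\}=\bigcup_{i\geq j}\Omega_i$ agrees a.e. with $\Omega_j$. Finally, $\det DR_j\geq4^j(j+1)^{2-2d}$ a.e. on $\Omega_j$, which gives (\ref{vol}).
\end{proof}

\begin{lemma}\label{lemma33}
For $j<J$ we have
\begin{equation}\label{mass}
K_{j+1}|\Sigma_{j+1}|\leq\sigma(\Omega_j).
\end{equation}
For $j\leq J$ and a.e. $x\notin\Omega_j$, either $D^2v_j(x)$ has the eigenvalue $-4^j$, or
\begin{equation}\label{jac}
\sigma(x)\leq K_j\det DS_j(x).
\end{equation}
\end{lemma}

\begin{proof}
We claim that $Z_{j+1}=R_j(X)$, and hence $Y_j=S_j(X)$, almost surely on $\{V(X)=v_j(X)\}$. For $j\leq i\leq J$, put $\underline V_i:=Q_{t_{j+1}-t_{i+1}}V_j\leq V_i$, so that $\underline V_J=v_j$. Suppose that $i>j$ and $V_i=\underline V_i$ at $Z_{i+1}$. Since $W_i\geq V_{i-1}\geq\underline V_{i-1}$, these three functions agree at $Y_i$, and $Y_i$ is also the minimizer in $Q_{\tau_i}\underline V_{i-1}(Z_{i+1})$. Now $\underline V_{i-1}\in\mathcal{C}_{t_i+4^{-j}}$, so $\underline V_{i-1}+\frac{|\cdot|^2}{2s_i}$ is strictly convex. It touches $W_i+\frac{|\cdot|^2}{2s_i}$ from below at $Y_i$. Therefore $Y_i\notin\mathcal{N}_i$ and $Z_i=Y_i$. By downward induction, $Z_{j+1}$ is the image of $X$ under the composition of these minimizer maps, which is $R_j$. This proves the claim.

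In particular, almost surely $Z_{j+1}\notin\Sigma_{j+1}$ when $X\notin\Omega_j$. So (\ref{mass}) follows from Lemma \ref{lemma31}(3).

Next, let $B$ be a compact set on which $V=v_j$, and on which $D^2v_j$ exists and does not have the eigenvalue $-4^j$. By Lemma \ref{inf}(2), $S_j(B)$ does not meet $\mathcal{N}_j$. Thus
\[
\sigma(B)\leq\mathbb{P}(Z_j\in S_j(B))\leq K_j\int_B\det DS_j.
\]
Since $B$ is arbitrary, (\ref{jac}) follows.
\end{proof}

For (\ref{E3}) we must know that $h$ is large on a fixed share of the mass in $\Omega_j$, and not only near the vacuum. We use a contact set argument of Alexandrov type. A similar extrapolation of two potentials is used in pluripotential theory \cite{DDL}.

\begin{lemma}\label{lemma34}
Let $c_0:=1-2^{-1/d}$. For $j<J$,
\begin{equation}\label{rec}
\sigma(\Omega_j)\leq2\sigma(\Omega_{j+1})+2\sigma(\{h\geq c_04^j\}).
\end{equation}
\end{lemma}

\begin{proof}
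Put
\[
\Phi:=\frac{|x|^2}2-t_{j+1}v_j,\qquad\Psi:=\Phi-2^{\frac1d}t_{j+1}(v_{j+1}-v_j).
\]
Then $\Phi$ is convex, $\nabla\Phi=R_j$, and $D^2\Psi=2^{1/d}(DS_{j+1}-c_0DR_j)$. Also $\Psi\leq\Phi$, with strict inequality exactly on $\Omega_j$. Let $\mathcal{K}$ be the set of points of $\Omega_j$ at which $\Psi$ has a global supporting plane from below.

Let $y=R_j(x_0)$ with $x_0\in\Omega_j$. The minimum of $\Psi(x)-y\cdot x$ over $\R^d$ is less than $\Phi(x_0)-y\cdot x_0$, which is the minimum of $\Phi(x)-y\cdot x$. So it is attained in $\Omega_j$. This shows that $\nabla\Psi(\mathcal{K})\supset\Sigma_{j+1}$. Almost everywhere on $\mathcal{K}$ we have $0\leq D^2\Psi\leq2^{1/d}DS_{j+1}$. By the area formula,
\[
|\Sigma_{j+1}|\leq2\int_{\mathcal{K}}\det DS_{j+1}.
\]
The functions $\det DS_{j+1}$ and $\det DR_j$ both have integral $1$ over $\T$, and they agree a.e. outside $\Omega_j$. Hence $\int_{\Omega_j}\det DS_{j+1}=|\Sigma_{j+1}|$, and
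\begin{equation}\label{half}
\int_{\Omega_j\setminus\mathcal{K}}\det DS_{j+1}\leq\frac12|\Sigma_{j+1}|.
\end{equation}

Let $B:=(\Omega_j\setminus\Omega_{j+1})\cap\{h<c_04^j\}$. Almost everywhere on $B$ we have $D^2V=D^2v_{j+1}$, and hence $DS_{j+1}\leq t_{j+1}M$. Almost everywhere on $\mathcal{K}$ we have $DS_{j+1}\geq c_0DR_j$, and $DR_j$ has the eigenvalue $1+t_{j+1}4^j$. Therefore $|B\cap\mathcal{K}|=0$. Moreover, $D^2v_{j+1}$ does not have the eigenvalue $-4^{j+1}$ a.e. on $B$. By (\ref{jac}), (\ref{half}) and (\ref{mass}),
\[
\sigma(B)\leq\frac12K_{j+1}|\Sigma_{j+1}|\leq\frac12\sigma(\Omega_j).
\]
This implies (\ref{rec}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop31}]
By (\ref{vj}), $-V\in\mathcal{C}_1$. Thus $M\geq0$ and $|\nabla V|\leq\sqrt d$. In the optimal plan, replace $X$ by $X+\zeta(X)$ and keep the other variables. By Lemma \ref{lemma31}(1), the cost grows by at most
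\[
\frac1{2\tau_J}\int\sigma\big(|\tau_J\nabla V+\zeta|^2-|\tau_J\nabla V|^2\big).
\]
As $\tau_J\geq1$, this gives (\ref{E1}).

Apply Lemma \ref{lemma33} with $j=J$ and use $0\leq DS_J\leq t_JM$. At a.e. point either $h\geq4^J$, or $\sigma\leq4^d\det M\leq(4h/d)^d$. This gives (\ref{E2}).

Let $\kappa:=1-1/\gamma_0$. Multiply (\ref{rec}) by $4^{j(1+\kappa)}$ and sum over $j<J$. The first term on the right contributes at most half of the left side, so
\[
\sum_{j<J}4^{j(1+\kappa)}\sigma(\Omega_j)\leq C\int\sigma h^{1+\kappa}.
\]
Almost everywhere outside $\Omega_j$ we have $h\leq d(1+4^j)$. By (\ref{vol}) and (\ref{mass}),
\[
\int h^2\leq C+C\sum_{j<J}16^j|\Omega_j|\leq C+C\sum_{j<J}4^j(j+1)^{2d-2}\sigma(\Omega_j)\leq C+C\int\sigma h^{1+\kappa}.
\]
The Young inequality $C\sigma h^\kappa\leq\frac12h+C'\sigma^{\gamma_0}$ now gives (\ref{E3}).
\end{proof}

\section{Vanishing artificial pressure}

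In Lemmas \ref{lemma41} and \ref{lemma42} we omit the index $\delta$. Their proofs use only (\ref{unif}) and the equations
\begin{equation}\label{sum}
\partial_t\vartheta+\dive m=0,\qquad\partial_tm+\dive\A=\mathcal{L}u,\qquad\A:=\vartheta u\otimes u+\Pi I.
\end{equation}
Note that $\vartheta_r>0$ and, by the Cauchy-Schwarz and Jensen inequalities,
\begin{equation}\label{CS}
\A_r\geq\frac{m_r\otimes m_r}{\vartheta_r}+\Pi_rI,\qquad\vartheta_r^{\gamma_0}\leq C\Pi_r.
\end{equation}

\subsection{Higher integrability of densities}

\begin{lemma}\label{lemma41}
If $\gamma_0>1$, then $\iint\Pi\vartheta^{1/d}\leq C$.
\end{lemma}

\begin{proof}
Fix $r$ and $J$. Let $\mathfrak{m}:=\int\vartheta$, $\sigma:=\vartheta_r/\mathfrak{m}$, $U:=m_r/\vartheta_r$ and $a:=\partial_tU+U\cdot\nabla U$. For every $k$, $U\in H^1(0,T;C^k)$ and $a\in L^2(0,T;C^k)$. By (\ref{sum}) and (\ref{CS}),
\[
\vartheta_ra=-\dive\mathbb{B}+\mathcal{L}u_r,\qquad\mathbb{B}:=\A_r-\vartheta_rU\otimes U\geq\Pi_rI.
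\]
The flow $X_t$ of $U$ transports $\sigma$, and $\ddot X_t=a(X_t,t)$. Put $e(t):=\mathcal{E}(\sigma(t))$. At time $t$, apply (\ref{E1}) to the displacements $\zeta_\pm:=X_{t\pm s}\circ X_t^{-1}-\id$. They satisfy
\[
\zeta_\pm=\pm sU(t)+o(s),\qquad\zeta_++\zeta_-=\int_{-s}^s(s-|\tau|)\,\ddot X_{t+\tau}\circ X_t^{-1}d\tau.
\]
Since the roles of two times can be exchanged in (\ref{E1}), $e$ is Lipschitz with constant at most $\sqrt d\sup_t\int\sigma|U|\leq C$. Adding the inequalities for $\zeta_+$ and $\zeta_-$ shows that the distributional second derivative of $e$ is at most $\sqrt d\|a(t)\|_{L^\infty}+\|U\|^2_{L^\infty_{x,t}}$. So $e$ is the sum of a concave function and a $W^{2,1}$ function, and its pointwise second derivative satisfies
\begin{equation}\label{e2}
\int_0^Te''(t)dt\geq-2\,\mathrm{Lip}(e)\geq-C.
\end{equation}

Let $t$ be a Lebesgue point of $\ddot X$ at which $e''$ exists, and let $V,M,h$ correspond to $\sigma(t)$. The same two inequalities, with $D^2V=I-M$, give
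\begin{align*}
\mathfrak{m}e''(t)&\leq\int\vartheta_r(a\cdot\nabla V+|U|^2)=\int\big(\tr\A_r-\mathbb{B}:M+\nu h\dive u_r\big)\\
&\leq C-\int\Pi_rh+\nu\|h\|_{L^2}\|\dive u(t)\|_{L^2}.
\end{align*}
By (\ref{E3}) and (\ref{CS}), $\|h\|_{L^2}^2\leq C+C\int\Pi_rh$. The Young inequality and (\ref{E2}) then yield
\[
\mathfrak{m}e''(t)+\frac14\int\Pi_r\min\{\sigma^{\frac1d},4^J\}\leq C+C\|\nabla u(t)\|_{L^2}^2.
\]
This inequality no longer contains $V$, so no measurable choice of $V$ is needed. Integrate it in time, use (\ref{e2}), and let $J\to\infty$ and then $r\to0$ by the Fatou lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
As in Proposition \ref{prop21}, a weak solution with positive mass satisfies (\ref{unif}) with $\delta=0$ and $\Pi=P(\rho,n)+C_0+2$. So Lemma \ref{lemma41} applies to it.
\end{proof}

\subsection{Compactness of momentum}

For the $\gamma$-law on $\R^3$, the next estimate and its threshold $\frac98$ are due to Liu-Zhang \cite{LZ}. We need it on $\T$. The proof below is guided by their strategy, which combines a projected determinant inequality with a cover built from the momentum equation.

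\begin{lemma}\label{lemma42}
If $\gamma_0>\gamma_d$, then $\|m\|_{L^2(0,T;H^{-s})}\leq C$ for some $s=s(d,\gamma_0)<1$.
\end{lemma}

\begin{proof}
For $d=2$ this follows from the bound on $m$ in $L^\infty(0,T;L^{2\gamma_0/(\gamma_0+1)})$ and the Sobolev embedding. Let $d\geq3$. Fix $r$ and $\varepsilon\in(0,\frac12)$, and put $N:=1+\iint|m_r|^2$. Constants may depend on $\varepsilon$.

\emph{Step 1: choice of a moving frame.} For $a\in[0,1]^d$, let $f^a(x):=\int_0^Tf(x+ta,t)dt$. For $k\in\mathbb{Z}^d\setminus\{0\}$, the Plancherel theorem in the variable $a_i$ for which $|k_i|$ is largest gives
\[
\int_{[0,1]^d}|\widehat{f^a}(k)|^2da\leq\frac C{|k|}\int_0^T|\widehat f(k,t)|^2dt.
\]
This is the gain of half a derivative known from velocity averaging \cite{GLPS}. Since $\|\dive u_r\|_{L^2(0,T;H^\varepsilon)}\leq Cr^{-\varepsilon}$, we can fix $a$ with
\begin{equation}\label{frame}
\|(\dive u_r)^a\|_{H^{1/2+\varepsilon}}\leq Cr^{-\varepsilon}.
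\end{equation}

\emph{Step 2: choice of a potential.} By (\ref{unif}), $|m_r|\leq Cr^{-d}$, $|\nabla m_r|+|\dive\A_r|\leq Cr^{-d-1}$ and $\|\mathcal{L}u_r\|_{L^2_{x,t}}\leq Cr^{-1}$. Therefore
\[
\int\sup_t|m_r(x+ta,t)|^3\leq C\iint|m_r|^2\big(|m_r|+|\partial_tm_r|+|\nabla m_r|\big)\leq Cr^{-d-1}N.
\]
So there is a smooth positive probability density $\sigma$ such that
\[
|m_r(x+ta,t)|^3\leq Cr^{-d-1}N\sigma(x)\quad\text{for all }x,t.
\]
The periodic Monge-Amp\`ere equation $\det(I+D^2\phi)=\sigma$ has a smooth solution with $I+D^2\phi>0$ \cite{CE}. Positivity alone gives $\|\nabla\phi\|_{L^\infty}+\|D^2\phi\|_{L^1}\leq C$. Hence $\|\nabla\phi(\cdot+y)-\nabla\phi\|^2_{L^2}\leq C|y|$, and $\|\Delta\phi\|_{H^{-1/2-\varepsilon}}\leq C$.

\emph{Step 3: the estimate.} Put $\A':=\vartheta(u-a)\otimes(u-a)+\Pi I$. Then $\A\leq C\A'$ because $\vartheta\leq C\Pi$, and
\[
(\partial_t+a\cdot\nabla)(m_r-\vartheta_ra)+\dive\A'_r=\mathcal{L}u_r.
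\]
Test this equation with $\nabla\phi(x-ta)$. The viscous term is $-\nu\int(\dive u_r)^a\Delta\phi$, so (\ref{frame}) gives
\[
\iint\A_r:\big(I+D^2\phi(x-ta)\big)\leq Cr^{-\varepsilon}.
\]
The integrand is at least $(\sigma(x-ta)\det\A_r)^{1/d}$, and (\ref{CS}) gives $\det\A_r\geq C^{-1}|m_r|^2\vartheta_r^{(d-1)\gamma_0-1}$. Thus
\[
\iint|m_r|^{\frac5d}\vartheta_r^{\frac{(d-1)\gamma_0-1}d}\leq Cr^{-\varepsilon-1-\frac1d}N^{\frac1d}.
\]
We have $|m_r|^2\leq\vartheta_r\tr\A_r\leq Cr^{-d}\vartheta_r$. Using this to bound the factor $|m_r|^{2-5/d}$, we get
\[
\iint|m_r|^2\vartheta_r^\beta\leq Cr^{-\varepsilon-\theta}N^{\frac1d},\qquad\beta:=\frac{(d-1)(\gamma_0-1)+\frac12}d>0,\qquad\theta:=d-\frac32+\frac1d.
\]
Also $\iint|m_r|^2/\vartheta_r\leq C$. Splitting at $\vartheta_r=k$ gives $N\leq1+Ck+Ck^{-\beta}r^{-\varepsilon-\theta}N^{1/d}$. Taking for $k$ a small multiple of $N$, we obtain $N^{1+\beta-1/d}\leq Cr^{-\varepsilon-\theta}$. Now
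\[
\frac\theta{1+\beta-\frac1d}=\frac{d(2d-3)+2}{2(d-1)\gamma_0+1}<2,
\]
because $\gamma_0>\gamma_d$. For small $\varepsilon$ this gives $N\leq Cr^{-2s_0}$ with $s_0<1$. If $s\in(s_0,1)$, then
\[
\|m\|^2_{L^2(0,T;H^{-s})}\leq C\int_0^1r^{2s-1}\|m_r\|^2_{L^2_{x,t}}dr\leq C.\qedhere
\]
\end{proof}

From now on the assumptions of Theorem \ref{thm1} or Theorem \ref{thm2} hold. We restore the index $\delta$ and pass to a subsequence, chosen diagonally in $T$. By (\ref{unif}) and the equations, $u_\delta\rightharpoonup u$ in $L^2(0,T;H^1)$, and $(\rho_\delta,n_\delta,m_\delta)\to(\rho,n,m)$ weakly in the spaces of Definition \ref{def}(1), uniformly in time. Put $\vartheta:=\rho+n$. By Lemma \ref{lemma42} and the Aubin-Lions lemma, after increasing $s<1$,
\begin{equation}\label{strongm}
m_\delta\to m\quad\text{in }L^2(0,T;H^{-s}).
\end{equation}
We may assume that $z_\delta$ generates a Young measure $\mathcal{Y}_{x,t}$ on $\R_+^2$, and we write $\av{b}:=\int b(z)d\mathcal{Y}_{x,t}(z)$. By Lemma \ref{lemma41}, $\iint\Pi_\delta\mathbf{1}_{\{\vartheta_\delta>k\}}\leq Ck^{-1/d}$. Since $P_\delta\to P$ locally uniformly,
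\begin{equation}\label{limP}
P_\delta(z_\delta)b(z_\delta)\rightharpoonup\av{Pb}\quad\text{in }L^1_{x,t}\quad\text{for bounded continuous }b.
\end{equation}
The same lemma gives $\rho\in L_{x,t}^{\gamma+1/d}\subset L^2_{x,t}$ and $n\in L_{x,t}^{\alpha+1/d}$.

\begin{lemma}\label{lemma43}
We have $m=\vartheta u$, $\vartheta|u|^2\in L^\infty(0,T;L^1)$, and $m_\delta\otimes u_\delta\to m\otimes u$ in distributions.
\end{lemma}

\begin{proof}
By Lemma \ref{DL} and the Aubin-Lions lemma, $T_k(\vartheta_\delta)$ converges strongly in $L^2(0,T;H^{-1})$. So $T_k(\vartheta_\delta)u_\delta\rightharpoonup\av{T_k(|z|)}u$. By the Cauchy-Schwarz inequality, $\|m_\delta-T_k(\vartheta_\delta)u_\delta\|_{L^1_{x,t}}\leq Ck^{(1-\gamma_0)/2}$. Letting $\delta\to0$ and then $k\to\infty$ gives $m=\vartheta u$. The bound on $|m|^2/\vartheta$ follows by convexity.

Let $\varphi$ be a test function. By (\ref{strongm}), $\iint\varphi m^i_\delta u^j_\delta$ tends to the duality pairing of $m^i$ with $\varphi u^j$. If $u^j$ is replaced by its truncation at heights $\pm k$, this pairing equals the Lebesgue integral, as one sees by mollification. The truncations converge to $u^j$ in $L^2(0,T;H^1)$, and $|m||u|$ is integrable. So the pairing equals $\iint\varphi m^iu^j$.
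\end{proof}

\subsection{Strong convergence of densities}

Define the effective viscous flux and the expansion rate of the state $z$ by
\[
F:=\av{P}-\nu\dive u\in L^1_{x,t},\qquad\Lambda(x,t,z):=\frac{P(z)-F(x,t)}\nu.
\]
The weak continuity of the flux, which goes back to Lions \cite{Lions}, leads to a kinetic equation for $\mathcal{Y}$. For one density, such equations appear in \cite{Serre91,Hil,PS}.

\begin{lemma}\label{lemma44}
We have $\av{\Lambda^2}\in L^1_{x,t}$. If $b\in C^1(\R_+^2)$ is constant outside a bounded set, then
\begin{equation}\label{kin}
\partial_t\av b+\dive(\av bu)=\av{(b-z\cdot\nabla b)\Lambda},\qquad\av b|_{t=0}=b(\rho_0,n_0).
\end{equation}
\end{lemma}

\begin{proof}
Put $b_\delta:=b(z_\delta)$, $\beta:=b_\delta-(b_\delta)_r$ and $\Phi:=\nabla\Delta^{-1}\beta$. Since $b_\delta$ is bounded, $\nabla\Delta^{-1}b_\delta$ is bounded in $C^{1/2}(\T)$, and so $|\Phi|\leq Cr^{1/2}$. By Lemma \ref{DL}, $g:=\partial_t\beta+\dive(\beta u_\delta)$ is bounded in $L^2_{x,t}$, uniformly in $\delta$ and $r$. By Lemma \ref{CM} and the Sobolev embedding,
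\[
w:=\partial_t\Phi+u_\delta\cdot\nabla\Phi=\nabla\Delta^{-1}g+\sum_j[u^j_\delta,\partial_j\nabla\Delta^{-1}]\beta
\]
is bounded in $L^2(0,T;H^s)$.

Let $\varphi\in C_c^\infty(\T\times(0,T))$. For fixed $\delta$ we have $m_\delta\in L^2_{x,t}$ and $\A_\delta\in L^q_{x,t}$ for some $q>1$, by $p_0>d$ and Lemma \ref{lemma41}. So we may test the momentum equation with $\varphi\Phi$. As $\Phi$ is a gradient, we obtain, with $F_\delta:=P_\delta(z_\delta)-\nu\dive u_\delta$,
\[
\iint\varphi F_\delta\beta=-\iint\varphi m_\delta\cdot w+O(r^{\frac12}).
\]
For a smooth compactly supported field $\psi$, integration by parts gives $|\iint\psi\cdot w|\leq C_\psi r^{1/2}$. Approximating $\varphi m$ by such fields in $L^2(0,T;H^{-s})$ and using (\ref{strongm}), we get
\[
\lim_{r\to0}\limsup_{\delta\to0}\Big|\iint\varphi F_\delta\beta\Big|=0.
\]
For fixed $r$, $(b_\delta)_r\to\av b_r$ uniformly, by the Arzel\`a-Ascoli theorem. Hence $F_\delta b_\delta\to F\av b$ in distributions. By (\ref{limP}), this means that
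\begin{equation}\label{flux}
b(z_\delta)\dive u_\delta\rightharpoonup\av{b\Lambda}\quad\text{in }L^2_{x,t}.
\end{equation}
By uniform approximation, (\ref{flux}) holds for continuous $b$ which are constant outside a bounded set. So (\ref{kin}) is the limit of the renormalized equation for $b(z_\delta)$.

Finally, let $f$ be a finite sum of products $\varphi(x,t)b(z)$ of continuous compactly supported functions. By (\ref{flux}),
\[
\iint\av{f\Lambda}=\lim_{\delta\to0}\iint f(x,t,z_\delta)\dive u_\delta\leq C\Big(\iint\av{f^2}\Big)^{\frac12}.
\]
By density and duality, $\iint\av{\Lambda^2}\leq C$.
\end{proof}

\begin{lemma}\label{lemma45}
The measure $\mathcal{Y}_{x,t}$ is a Dirac mass a.e. on $\{\rho>0\}$, and for a.e. $t$,
\begin{equation}\label{nmass}
\int_{\{\rho(t)>0\}}n(t)\,dx=\int_{\{\rho_0>0\}}n_0\,dx.
\end{equation}
If $\alpha\geq2-\frac1d$, it is also a Dirac mass a.e. on $\{n>0\}$.
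\end{lemma}

\begin{proof}
As $\rho\in L^2_{x,t}$, Lemma \ref{paths} provides a measure $\mathbb{Q}$ on the paths of $u$. We apply that lemma to (\ref{kin}) for a countable dense family of $b\in C_c^1(\R_+^2)$, and evaluate all functions along a path $X$. For $\mathbb{Q}$-a.e. $X$, the initial state $z_0:=(\rho_0,n_0)(X(0))$ is nonzero, the functions $F$, $\dive u$ and $\av{\Lambda^2}$ belong to $L^1(0,T)$, and the measures
\[
\eta_t:=\exp\Big(\int_0^t\dive u\,d\tau\Big)\mathcal{Y}_{X(t),t}
\]
satisfy, for a.e. $t$ and all $b\in C_c^1(\R_+^2)$,
\begin{equation}\label{ode}
\int b\,d\eta_t=b(z_0)+\int_0^t\!\!\int(b-z\cdot\nabla b)\Lambda\,d\eta_\tau d\tau.
\end{equation}
Fix such a path; constants may now depend on it. Let $\pi_t:=|z|\eta_t$. Take $b=|z|f$, and allow $f$ to depend on time by approximation with sums of products. This gives
\begin{equation}\label{pi}
\int f(z,t)d\pi_t=|z_0|f(z_0,0)+\int_0^t\!\!\int(\partial_\tau f-\Lambda z\cdot\nabla f)\,d\pi_\tau d\tau
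\end{equation}
for $f$ with bounded support which is absolutely continuous in time with values in $C^1$.

\emph{Step 1: no mass arrives from infinity.} Let $A(t):=\nu^{-1}\int_0^t|F|d\tau$ and $f:=\chi(|z|e^{A(t)}/k)$. Since $\chi'\leq0$,
\[
\partial_tf-\Lambda z\cdot\nabla f\leq C\Big(\Lambda-\frac{|F|}\nu\Big)_+\mathbf{1}_{\{|z|\geq ke^{-A(T)}\}}.
\]
Where $\nu\Lambda>|F|$ we have $P(z)\leq2\nu\Lambda$, and so $|z|\leq C(1+\Lambda)$ by (\ref{P}). The last term of (\ref{pi}) is therefore at most
\[
C\int_0^T\av{(1+\Lambda^2)\mathbf{1}_{\{|z|\geq ke^{-A(T)}\}}}dt,
\]
which tends to zero as $k\to\infty$. Hence $\pi_t(\R_+^2)\leq|z_0|$.

\emph{Step 2: the initial atom persists.} Write $z=e^y(\omega,1-\omega)$ for $z\neq0$, so that $z\cdot\nabla=\partial_y$. Let $(y_0,\omega_0)$ be the coordinates of $z_0$, and let $p(y):=\nu^{-1}P(e^yz_0/|z_0|)$. By (\ref{P}), $p$ is locally Lipschitz, bounded below, and bounded near $-\infty$. So the problem
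\[
\dot Y=\frac F\nu-p(Y),\qquad Y(0)=y_0,
\]
has a bounded solution on $[0,T]$. Let $L$ be the Lipschitz constant of $p$ within distance $2$ of its range. For $0<\varepsilon,\varepsilon'<1$, take
\[
f:=\chi\Big(\frac{|\omega-\omega_0|}{\varepsilon'}\Big)\chi(\xi),\qquad\xi:=\frac{e^{L(T-t)}}\varepsilon|y-Y(t)|.
\]
No derivative in (\ref{pi}) falls on the first factor, so letting $\varepsilon'\to0$ restricts the integrals to the ray $\omega=\omega_0$. On this ray,
\[
\partial_tf-\Lambda\partial_yf=-\chi'(\xi)\frac{e^{L(T-t)}}\varepsilon\Big(L|y-Y|+\mathrm{sgn}(y-Y)\big(p(y)-p(Y)\big)\Big)\geq0.
\]
Letting $\varepsilon\to0$, we find that $\pi_t$ has an atom of mass at least $|z_0|$ at $z(t):=e^{Y(t)}z_0/|z_0|$. By Step 1, $\eta_t$ is carried by $\{0,z(t)\}$.

\emph{Step 3: no vacuum appears.} In (\ref{ode}), take $b=1$ near $0$ and $b=0$ near the curve $z([0,T])$. This gives $\eta_t(\{0\})=-\nu^{-1}\int_0^tF\eta_\tau(\{0\})d\tau$. By the Gr\"onwall inequality, $\eta_t(\{0\})=0$.

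Thus $\mathcal{Y}_{X(t),t}$ is the Dirac mass at $z(t)$, for a.e. $t$ and $\mathbb{Q}$-a.e. $X$. Since $X(t)$ has distribution $\rho(t)dx$, the first assertion follows. Moreover, $(n/\rho)(X(t),t)=(n_0/\rho_0)(X(0))$, and integration against $\mathbb{Q}$ gives (\ref{nmass}). If $\alpha\geq2-\frac1d$, then $n\in L^2_{x,t}$ and we can exchange $\rho$ and $n$.
\end{proof}

It remains to treat the region occupied by the second phase alone, when $n$ need not be square integrable. Here we follow Feireisl's argument \cite{FNP,F}, written in terms of $\mathcal{Y}$ as in \cite{HPZ,LZ}.

\begin{lemma}\label{lemma46}
In case {\rm(c)} of Theorem \ref{thm2}, $\mathcal{Y}_{x,t}$ is a Dirac mass a.e.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma45}, at a.e. point $\mathcal{Y}$ is either a Dirac mass or is carried by $\{z_1=0\}$. It therefore suffices to show that $s:=|z|$ has zero variance under $\mathcal{Y}$. By (c), there are $R,c'>0$ such that the difference quotient of $P(0,\cdot)$ between $s$ and $s'$ is at least $c'$ if $\max\{s,s'\}\geq R$, and is bounded otherwise. We write variances and covariances as double integrals against $\mathcal{Y}\otimes\mathcal{Y}$. This gives
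\begin{equation}\label{var}
v:=\av{(s-\vartheta)^2}\leq C(1+\av{\Lambda^2})\in L^1_{x,t}
\end{equation}
and, uniformly in $k$,
\begin{equation}\label{cov}
\av{T_k(s)}\av P-\av{T_k(s)P}\leq C\av{(\sqrt s-\sqrt\vartheta)^2}\leq C\mathcal{D},\qquad\mathcal{D}:=\av{s\log s}-\vartheta\log\vartheta\in L^1_{x,t}.
\end{equation}

Let $g_k:=\av{T_k(s)}$. By (\ref{kin}), $\partial_tg_k+\dive(g_ku)=f_k$ with $|f_k|\leq\av{s|\Lambda|\mathbf{1}_{\{s>k\}}}$. Let $\beta\in C^1(\R_+)$ be constant on $[K,\infty)$. If $g_k\leq K$ and $k\geq2K$, then $\mathcal{Y}(\{s\leq2K\})\geq\frac12$, so $\vartheta\leq2K+\sqrt{2v}$. Hence, by (\ref{var}),
\[
|\beta'(g_k)f_k|\leq C_\beta(1+v)^{\frac12}\av{\Lambda^2\mathbf{1}_{\{s>k\}}}^{\frac12}\to0\quad\text{in }L^1_{x,t}\quad\text{as }k\to\infty.
\]
Renormalize the equation for $g_k$ by Lemma \ref{DL}, let $k\to\infty$, and subtract the result from (\ref{kin}) for $b=\beta(s)$. With $\Theta(s):=s\beta'(s)-\beta(s)$, we obtain for a.e. $t$
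\[
\int\big(\av{\beta(s)}-\beta(\vartheta)\big)(t)=\int_0^t\!\!\int\big(\Theta(\vartheta)\dive u-\av{\Theta(s)\Lambda}\big).
\]
We use this for $\beta_k(s):=-s\int_s^\infty T_k(\tau)\tau^{-2}d\tau$, which is allowed by approximation with $\beta_k(\cdot+\varepsilon)$. Then $\Theta=T_k$. Since $\beta_k''=T_k'(s)/s$ increases to $1/s$, the left side tends to $\int\mathcal{D}(t)$ as $k\to\infty$. By (\ref{cov}), the right side is at most
\[
\iint|T_k(\vartheta)-g_k||\dive u|+C\int_0^t\!\!\int\mathcal{D}.
\]
The first term tends to zero by dominated convergence, since $|T_k(\vartheta)-g_k|\leq\sqrt v$. The Gr\"onwall inequality gives $\mathcal{D}=0$, and so $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and Theorem \ref{thm2}]
Where $\rho=n=0$, the measure $\mathcal{Y}$ is the Dirac mass at $0$. In Theorem \ref{thm1} and in case (b), (\ref{nmass}) and the conservation of $\int n$ show that $n=0$ a.e. on $\{\rho=0\}$. So in these cases, and in case (a), Lemma \ref{lemma45} shows that $\mathcal{Y}$ is a Dirac mass a.e. In case (c) this is Lemma \ref{lemma46}.

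Therefore, along a subsequence, $(\rho_\delta,n_\delta)\to(\rho,n)$ a.e. and in $L^1_{x,t}$, and $\av P=P(\rho,n)$. Together with Lemma \ref{lemma43}, this allows us to pass to the limit in the equations and in the renormalized equations. We obtain properties (1)-(3) of Definition \ref{def}.

For (4), recall that the initial energies converge. The kinetic energy and the dissipation are weakly lower semicontinuous. Since $G_\delta\to G$ locally uniformly, the Fatou lemma applies to the nonnegative functions $G_\delta(z_\delta)+C(1+\vartheta_\delta)$ at a.e. time. The energy inequality follows, and both theorems are proved.
\end{proof}

\section{Appendix}

We begin with the operators of Section 3. Part (1) below is standard; see \cite{LL}.

\begin{lemma}\label{inf}
{\rm(1)} Functions in $\mathcal{C}_1$ are $\sqrt d$-Lipschitz, and $Q_tQ_{t'}=Q_{t+t'}$. If $f\in\mathcal{C}_s$ and $0<t<s$, then $Q_tf\in C^{1,1}$,
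\[
-\frac1{s-t}I\leq D^2Q_tf\leq\frac1tI,
\]
and the unique minimizer in $Q_tf(x)$ is $y=x-t\nabla Q_tf(x)$.

{\rm(2)} Suppose in addition that $f+\frac{|\cdot|^2}{2s}$ is affine on a segment $[y-e,y+e]$ with $e\neq0$. If $D^2Q_tf(x)$ exists, it has the eigenvalue $-\frac1{s-t}$.

{\rm(3)} Let $f\in C(\T)$. For each $y$ there is a random vector $\xi$, whose law depends measurably on $y$, with $\E\xi=0$, $|\xi|\leq\sqrt d$ and $\Gamma_sf(y)=\E[f(y+\xi)+\frac{|\xi|^2}{2s}]$.
\end{lemma}

\begin{proof}
For (2), let $p:=(x-y)/t$. Then
\[
f(y')\geq f(y)+p\cdot(y'-y)-\frac{|y'-y|^2}{2s}\quad\text{for all }y',
\]
with equality on the segment. Let $|\theta|\leq1$ and $x':=x+\theta(1-t/s)e$. The sum of the right side and $\frac{|x'-y'|^2}{2t}$ is strictly convex in $y'$, with its minimum at $y+\theta e$. So $y+\theta e$ is the minimizer in $Q_tf(x')$, and $\nabla Q_tf(x')=p-\theta e/s$. Differentiation in $\theta$ gives the claim.

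For (3), note that $\Gamma_sf+\frac{|\cdot|^2}{2s}$ is the convex envelope of $f+\frac{|\cdot|^2}{2s}$. By the Carath\'eodory theorem, its value at $y$ is attained by a convex combination of at most $d+1$ contact points of one supporting plane. These points minimize $f+\frac{|\cdot-w|^2}{2s}$ for a common $w$. By periodicity they lie within $\sqrt d/2$ of $w$, and hence within $\sqrt d$ of $y$. The admissible laws depend on $y$ with compact graph, so a measurable choice exists.
\end{proof}

\begin{lemma}[DiPerna-Lions \cite{DPL}]\label{DL}
Let $u\in L^2(0,T;H^1)$.

{\rm(1)} If $g\in L^\infty_{x,t}$, then the $L^2_{x,t}$ norm of $\dive(g_ru)-\dive(gu)_r$ is at most $C\|g\|_{L^\infty_{x,t}}\|\nabla u\|_{L^2_{x,t}}$, and it tends to zero as $r\to0$.

{\rm(2)} Let $g\in L^2_{x,t}$, possibly vector valued, solve $\partial_tg+\dive(gu)=f\in L^1_{x,t}$ with initial value $g_0\in L^1$. If $b\in C^1$ has bounded gradient, then
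\[
\partial_tb(g)+\dive(b(g)u)=\big(b(g)-g\cdot\nabla b(g)\big)\dive u+\nabla b(g)\cdot f,\qquad b(g)|_{t=0}=b(g_0).
\]
\end{lemma}

\begin{lemma}\label{paths}
Let $u\in L^2(0,T;H^1)$. Let $0\leq\rho\in L^2_{x,t}$ be weakly continuous in $L^1$ and solve $\partial_t\rho+\dive(\rho u)=0$. There is a finite measure $\mathbb{Q}$ on the absolutely continuous solutions of $\dot X=u(X,t)$ under which $X(t)$ has distribution $\rho(t)dx$ for every $t$. It has the following properties.

{\rm(1)} Let $g\in L^\infty_{x,t}$ solve $\partial_tg+\dive(gu)=f\in L^2_{x,t}$ with initial value $g_0\in L^\infty$. For $\mathbb{Q}$-a.e. $X$ and a.e. $t$,
\[
g(X(t),t)=g_0(X(0))+\int_0^t(f-g\dive u)(X(\tau),\tau)d\tau.
\]

{\rm(2)} If $f\in L^1_{x,t}$, then $f(X(\cdot),\cdot)\in L^1(0,T)$ for $\mathbb{Q}$-a.e. $X$.
\end{lemma}

\begin{proof}
Since $\rho u\in L^1_{x,t}$, the existence of $\mathbb{Q}$ is Ambrosio's superposition principle \cite{AC}.

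By Lemma \ref{DL}(1), $\partial_tg_r+u\cdot\nabla g_r\to f-g\dive u$ in $L^2_{x,t}$, and hence in $L^1(\rho\,dxdt)$. Applying the chain rule to $g_r(X(t),t)$ and letting $r\to0$ in $L^1(\mathbb{Q}\otimes dt)$ gives (1).

Now apply (1) to $g=T_k(\log(1+\rho))$, using Lemma \ref{DL}(2), and let $k\to\infty$. For a.e. $X$ and $t$,
\[
\log\big(1+\rho(X(t),t)\big)\leq\log\big(1+\rho(X(0),0)\big)+\int_0^T|\dive u|(X(\tau),\tau)d\tau.
\]
The right side is finite for a.e. $X$, because $\rho\dive u\in L^1_{x,t}$. So $\rho$ is essentially bounded along almost every path. Part (2) follows, since
\[
\int\!\!\int_0^T\frac{|f|}{1+\rho}(X(t),t)\,dt\,d\mathbb{Q}\leq\|f\|_{L^1_{x,t}}.\qedhere
\]
\end{proof}

The last lemma is the commutator estimate of Coifman-Meyer \cite{CM}; see \cite[Section 5]{LS} for the periodic form. As above, $\Delta^{-1}$ is applied after subtracting the mean.

\begin{lemma}\label{CM}
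For $1<q<2$, $\ \|[f,\partial_i\partial_j\Delta^{-1}]g\|_{W^{1,q}(\T)}\leq C_q\|f\|_{H^1}\|g\|_{L^\infty}$.
\end{lemma}

\end{document}
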